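# Sharp Asymptotics for the Slow Phase of Fixed-Energy Activated Random Walks

Claude

*Autonomous unpublished manuscript*

## Abstract

We study Activated Random Walks on a ring of $N$ sites, for every sleep rate and every supercritical density. We determine the expected number of jumps before stabilization up to a factor $1+o(1)$, and show that the number of jumps divided by its mean is asymptotically exponential. At densities below one, the prefactor has order $N^{5/2}$ and depends on the sleep rate only through the curvature of the rate function. With exactly $N$ particles, the mean is asymptotic to $2N^2(1-e^{-2\lambda})^{-N}$.

**Keywords:** activated random walks; slow phase; metastability; Eyring–Kramers formula.

## 1 Introduction

In the Activated Random Walk (ARW) model, an active particle jumps at rate 1 to a uniformly chosen neighbor. When alone at its site, it falls asleep at rate $\lambda\in(0,\infty)$, and it then stays there until another particle arrives. The survey [Rol20] covers the basic theory. On $\mathbb Z$, a critical density $\zeta_c=\zeta_c(\lambda)\in(0,1)$ separates fixation from sustained activity [RS12, RSZ19, HRR23].

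We consider the ring $\mathbb Z_N$ with $k\le N$ active particles at arbitrary deterministic positions. Let $\mathcal J$ be the number of jumps made before all particles are asleep. De Lima, Rolla and Terra proved that $\mathbb P(\mathcal J\ge e^{\delta N})\ge1-e^{-\delta'N}$ for some $\delta,\delta'>0$ when the density is close enough to 1 ([LRT24], [Ter24, Theorem 1.1]). The theorem below replaces this bound by an asymptotic equivalent that holds at every supercritical density.

**Theorem 1.1.** *For every $0<\lambda<\infty$ there is a continuous convex function $I:[0,1]\to[0,\infty)$ with the following properties.*

*(i) $I$ vanishes exactly on $[0,\zeta_c]$, and $I'(\zeta_c)=0$. On $(\zeta_c,1)$ it is $C^\infty$ with $I''>0$. Moreover $I(1)=-\log(1-e^{-2\lambda})$.*

*(ii) Take any sequence of initial configurations with $k\le N$ and $k/N\to\zeta\in(\zeta_c,1]$, and put $h=N-k$. Then $\mathcal J/\mathbb E\mathcal J$ converges in law to an exponential variable of mean one, and*

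$$\mathbb E\mathcal J=(1+o(1))\,2N^2\,\Gamma\,e^{NI(k/N)},\qquad \Gamma=\begin{cases}\sqrt{2\pi N/I''(\zeta)}&\text{if }\zeta<1,\\ h!\,e^h/h^h&\text{if }\zeta=1,\end{cases}$$

*where $0^0=1$. In particular, $\mathbb E\mathcal J\sim2N^2(1-e^{-2\lambda})^{-N}$ when $k=N$.*

A slow phase was first found for small $\lambda$ in [BGHR19], and on higher-dimensional tori in [FG22, AFG24]. The closest earlier result is due to Hoffman, Johnson and Junge [HJJ24, Proposition 8.12]. They showed that on the ring the change from polynomial to exponential time takes place at $\zeta_c$. In the slow phase, these works give lower bounds of exponential order.

The function $I$ is the upper-tail rate function for the number of particles in the stationary state of driven-dissipative ARW on an interval. Its existence follows quickly from a superadditivity theorem of Forien [For25], and its zero set from [HJJ24]. Most of our work concerns the prefactor and the regularity of $I$ that it requires. We do not treat sequences with $k/N\to\zeta_c$, and the method is one-dimensional.

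The strategy is to read the stacks of instructions backwards from the moment of stabilization. This expresses $1/\mathbb E\mathcal J$ through a partition function of words on the ring that avoid certain patterns. We show that long forbidden patterns are exponentially rare, so that two rings can be cut open and joined into one. The normalized partition function therefore satisfies $Z_{2N}\approx Z_N^2$, which forces $Z_N\to1$. This is why Theorem 1.1 contains no further unknown constant.

Several ideas come from elsewhere. Stable odometers are used as in [HJJ24], and exact sampling and mixing as in Levine and Liang [LL21]. The view of stabilization as a random number of steps of a driven chain appears in [JJM26]. The forbidden patterns are analogues of those in Dhar's burning test [Dha90] and Wilson's cycle popping [Wil96]. The exponential law follows the scheme of [Ald82], and the joining of rings is in the spirit of cluster swapping [She05]. The proof that $I'(\zeta_c)=0$ adapts the use of slowly varying linear statistics in the theory of number rigidity [GP17].

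Section 2 sets up the model, and Section 3 introduces the backward reading. In Section 4 we deduce Theorem 1.1 from three propositions. The first two are proved in Sections 5 and 6, and the third in Sections 7 to 9.

## 2 Description of the model

Put $p=\lambda/(1+\lambda)$ and $\mathbb N=\{0,1,\dots\}$. For a configuration or an odometer $f$, we write $|f|=\sum_xf(x)$, a signed sum. Positive constants $c,C$ may depend on $\lambda$ and may change from line to line.

Let $V$ be the ring or a finite interval. Particles that leave an interval are lost, and proper arcs of the ring count as intervals. Each site $x$ carries *jumps* $\xi_x(i)$, $i\ge1$, uniform on $\{-1,1\}$, and Bernoulli($p$) *marks* $s_x(i)$, $i\ge0$. All these variables are independent. In the usual site-wise construction, $s_x(i)=1$ means that a sleep instruction lies between the $i$-th and the $(i+1)$-st jump instruction. Thus a site that has made $i$ jumps makes another one exactly when it comes to hold more than $s_x(i)$ particles.

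An *odometer* is an element $u\in\mathbb N^V$. Its net outflow at $x\in V$ is

$$\Phi u(x)=u(x)-\sum_{z\in V}\#\{1\le i\le u(z):z+\xi_z(i)=x\}.$$

We call $u$ *stable* for $\sigma\in\mathbb Z^V$ if $\sigma(x)-\Phi u(x)\le s_x(u(x))$ for all $x\in V$.

Since $\Phi u(x)$ is nonincreasing in $u(z)$ for $z\ne x$, the minimum of two stable odometers is stable. For the same reason, legal topplings can never exceed a stable odometer. So if $\sigma\ge0$ is a configuration of active particles, the least stable odometer $u_\sigma$ counts the jumps made during stabilization. The final configuration is $\eta_\sigma=\sigma-\Phi u_\sigma\in\{0,1\}^V$. This is the least action principle. We also use freely that the instructions not yet read by a toppling procedure keep their law and are independent of those already read.

For the rest of this section, $V$ is an interval with $n$ sites. Let $\pi_n$ be the law of $\eta_\sigma$ for $\sigma\equiv1$, and let $S_n$ be the number of particles under $\pi_n$. We use four known facts.

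- **(F1)** If $\sigma\ge1$, then $\eta_\sigma$ has law $\pi_n$ [LL21, Theorem 1 and its proof].
- **(F2)** If $\sigma\ge0$, then $|\eta_\sigma|$ is stochastically dominated by $S_n$. This is the monotonicity lemma of [For25] combined with (F1).
- **(F3)** For $n,n'\ge1$, the variable $S_{n+n'+1}$ stochastically dominates the sum of independent copies of $S_n$ and $S_{n'}$ [For25, Proposition 1].
- **(F4)** For every $\epsilon>0$, $\mathbb P(|S_n-\zeta_cn|\ge\epsilon n)$ decays exponentially in $n$ [HJJ24, Theorem 8.4 and Proposition 8.5].

The sum $|\Phi u|$ counts the jumps that leave $V$, so it is nondecreasing in $u$. By (F2), for every $\sigma\ge0$,

$$\mathbb P(\text{some stable }u\text{ has }|\sigma-\Phi u|\ge k)=\mathbb P(|\eta_\sigma|\ge k)\le\mathbb P(S_n\ge k).\tag{2.1}$$

The next lemma is a relative of the preemptive Abelian property of [HJJM25].

**Lemma 2.1.** *Let $0\le\sigma\le\sigma'$. Consider the event that $|\eta_\sigma|\ge k$ and that some $u\ge u_\sigma+1$ is stable for $\sigma'$ with $|\sigma'-\Phi u|\ge k$. Its probability is at most $\mathbb P(S_n\ge k)^2$.*

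*Proof.* Stabilize $\sigma$ and shift the stacks by $u_\sigma$. In the shifted stacks, only the marks of index 0 can have been read. Replace them by independent copies. On the event in question, $u-u_\sigma$ is stable for $\eta_\sigma+\sigma'-\sigma$ and leaves at least $k$ particles. The replacement does not affect this, because $u-u_\sigma\ge1$. Now apply (2.1) twice. $\square$

**Lemma 2.2.** *Let $\Delta_n=\max\{|v|:v\in\mathbb N^V,\ \Phi v\le1\}$. Then $\mathbb P(\Delta_n>t)\le4^ne^{-ct/n^2}$.*

*Proof.* Walk two particles from each site until they leave $V$, ignoring the marks. The resulting odometer $u$ has $\Phi u\equiv2$. Suppose $\Phi v\le1$, and put $U=\{v>u\}$. Compared with $u$, the odometer $v$ has at least as many jumps out of $U$ and at most as many into $U$. Hence $\sum_U\Phi v\ge\sum_U\Phi u$, which forces $U=\emptyset$. So $\Delta_n\le|u|$, and $|u|$ is a sum of $2n$ independent exit times $\tau_i$ with $\mathbb Ee^{c\tau_i/n^2}\le2$. $\square$

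## 3 Reading the stacks backwards

### 3.1 Words and bubbles

A *letter* consists of a value $\eta\in\{0,1\}$ together with jumps and marks $(\xi(i),s(i))_{i\ge1}$. Let $m$ be the finite measure on letters that gives weight $p^\eta$ to $\eta$ and the law of Section 2 to the jumps and marks. A *word* on $V$ assigns a letter to each site. Product measures on words are also denoted by $m$. A site with $\eta(x)=0$ is a *vacancy*.

A *bubble* of a word is a nonzero $v\in\mathbb N^V$ such that

$$\eta(x)+\Phi v(x)\le s_x(v(x))\qquad\text{whenever }v(x)\ge1,$$

where $\Phi$ is computed from the jumps of the word. A word on an interval is *allowed* if it has no bubble. Let $\mathcal A_n$ be the set of allowed words of length $n$. The definition gives three properties.

- **(B1)** A bubble of a subword, extended by zero, is a bubble of the word. The restriction of a bubble to a connected component of its support is a bubble of the subword there.
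- **(B2)** Changing some $\eta(x)$ to 1, or some mark to 0, creates no new bubble.
- **(B3)** Every bubble satisfies $\Phi v\le1$. On an interval, Lemma 2.2 therefore bounds $|v|$.

Extend the stacks of Section 2 independently to all integer indices. Let $\mathcal U_\sigma$ be the set of stable odometers $u$ with $\sigma-\Phi u\in\{0,1\}^V$. For $u\in\mathcal U_\sigma$, let $\omega(u)$ be the word with configuration $\sigma-\Phi u$, jumps $\xi_x(u(x)+1-i)$ and marks $s_x(u(x)-i)$.

For nonzero $v\le u$, the odometer $u-v$ is stable exactly when $v$ is a bubble of $\omega(u)$. Indeed, stability is automatic at the sites where $v(x)=0$. Hence

$$u=u_\sigma\iff\omega(u)\text{ has no bubble }v\le u.\tag{3.1}$$

**Lemma 3.1.** *Let $V$ be an interval with $n$ sites, let $F$ be a measurable set of words, and put $g_n=2^n/(n+1)$. As $\min\sigma\to\infty$,*

*(i) $\mathbb E\,\#\{u\in\mathcal U_\sigma:\omega(u)\in F\}\to g_n\,m(F)$;*

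*(ii) $\mathbb P(\omega(u_\sigma)\in F)\to g_n\,m(F\cap\mathcal A_n)$.*

*Proof.* Fix $u$ and $\eta$. Reversing the stacks at $u$ preserves their law and the value of $\Phi u$. The marks $s_x(u(x))$ are independent of the reversed stacks, and they dominate $\eta$ with probability $p^{|\eta|}$. Summing over $u$ and $\eta$, the expectation in (i) equals $\int_F\mathcal N_\sigma\,dm$, where

$$\mathcal N_\sigma=\#\{u\in\mathbb N^V:\Phi u=\sigma-\eta\}.$$

Walk the particles of $\sigma-\eta$ out of $V$ using the jumps of the word, and let $u_0$ be the resulting odometer. Then $u_0\ge\Phi u_0=\sigma-\eta$. By least action with all marks equal to zero, every $u$ counted by $\mathcal N_\sigma$ dominates $u_0$. Thus $\mathcal N_\sigma$ is the number of solutions of $\Phi v=0$ for the stacks shifted by $u_0$. Its law does not depend on $\sigma$. It is independent of $\eta$, of the marks, and of the jumps of index less than $\min\sigma$.

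Let $P$ be the matrix of simple random walk killed outside $V$. Then $\mathbb P(\Phi v=0)$ is the coefficient of $\prod_xt_x^{v(x)}$ in $\prod_x(\sum_zP(x,z)t_z)^{v(x)}$. By MacMahon's master theorem, these coefficients sum over $v$ to $1/\det(\mathrm{Id}-P)=g_n$. This proves (i) when $F$ depends on finitely many instructions. The general case follows by approximation, since the variables $\mathcal N_\sigma$ are uniformly integrable.

Let $\mathcal A_n^D$ be the set of words with no bubble bounded by $D$. Every $u\in\mathcal U_\sigma$ satisfies $u\ge\sigma-1$. By (3.1), when $\min\sigma>D$, the probability in (ii) lies between the expectations in (i) for $F\cap\mathcal A_n$ and for $F\cap\mathcal A_n^D$. Let $\min\sigma\to\infty$ and then $D\to\infty$. $\square$

By (F1) and Lemma 3.1(ii), $\pi_n(\eta)$ is $g_n$ times the measure of the allowed words with configuration $\eta$. So (B2) gives

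$$\pi_n(\eta+\mathbf 1_x)\ge p\,\pi_n(\eta)\qquad\text{if }\eta(x)=0.\tag{3.2}$$

For a partition of $V$ into intervals $V_i$ of lengths $n_i$, (B1) gives

$$\pi_n(\eta)\le\prod_i(n_i+1)\,\pi_{n_i}(\eta|_{V_i}).\tag{3.3}$$

### 3.2 Bubbles that cover an interval

Let $x$ be a site of an interval of length $n$. Define $\mathcal B_{n,x}$ as the set of words with two properties:

- the subwords strictly to the left and strictly to the right of $x$ are allowed;
- once $\eta(x)$ is set to 0, there is a bubble that is positive at every site.

**Lemma 3.2.** *For all $n$, $x$ and $k$,*

$$g_n\,m(\mathcal B_{n,x}\cap\{|\eta|=k\})\le2n^4\,\mathbb P(S_n\ge k-1)^2+Ce^{-cn^2}.$$

*Proof.* Let $F=\mathcal B_{n,x}\cap\{\eta(x)=0,\ |\eta|\ge k-1\}$. The measure on the left is at most $2m(F)$. Let $F_D\subset F$ be the words with an everywhere positive bubble bounded by $D$. Take $\min\sigma>D$, and count the $u\in\mathcal U_\sigma$ with $\omega(u)\in F_D$.

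Each such $u$ satisfies $u\ge u_\sigma+1$ and forces $|\eta_\sigma|\ge k-1$. By Lemma 2.1, one exists with probability at most $\mathbb P(S_n\ge k-1)^2$.

Suppose two of them, $u$ and $u'$, agree at $x$. Then $u-\min(u,u')$ is zero or is a bubble of $\omega(u)$ vanishing at $x$. Property (B1) excludes the latter, so by symmetry $u=u'$. Moreover, $u-u_\sigma$ has net outflow at most 1 in the stacks shifted by $u_\sigma$. The count is therefore at most a variable distributed as $\Delta_n$. By Lemma 2.2, its mean is at most $n^4\mathbb P(S_n\ge k-1)^2+Ce^{-cn^2}$. Apply Lemma 3.1(i) and let $D\to\infty$. $\square$

## 4 Proof of the main theorem

Let $\mathcal C_N$ be the set of words on $\mathbb Z_N$ that are allowed on every proper arc, and define

$$W_N(h)=2^N\,m(\mathcal C_N\cap\{|\eta|=N-h\}).$$

**Proposition 4.1.** *The functions $I_n(\zeta)=-\frac1n\log\mathbb P(S_n\ge\zeta n)$ converge uniformly on $[0,1]$ to a continuous convex function $I$ with zero set $[0,\zeta_c]$. Moreover $I(1)=-\log(1-e^{-2\lambda})$ and $I'(\zeta_c)=0$.*

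**Proposition 4.2.** *In the setting of Theorem 1.1(ii), $\mathcal J/\mathbb E\mathcal J$ converges in law to an exponential variable of mean one, and $\mathbb E\mathcal J\sim2N^2/W_N(h)$.*

**Proposition 4.3.** *The function $I$ is $C^\infty$ with $I''>0$ on $(\zeta_c,1)$. In the setting of Theorem 1.1(ii), $W_N(h)\sim\Gamma^{-1}e^{-NI(k/N)}$.*

*Proof of Theorem 1.1.* Part (i) is contained in Propositions 4.1 and 4.3. For part (ii), insert the asymptotics of $W_N(h)$ into Proposition 4.2. $\square$

## 5 The rate function

In this section we prove Proposition 4.1.

### 5.1 Existence and convexity

Let $k\le k'\le n$. Filling at most $k'-k$ vacancies and using (3.2), we get

$$\mathbb P(S_n\ge k)\le p^{-(k'-k)}\sum_{i\le k'-k}\binom ni\,\mathbb P(S_n\ge k').$$

So the $I_n$ are uniformly bounded, and $|I_n(\zeta)-I_n(\zeta')|\le\delta(|\zeta-\zeta'|+1/n)$ for a nondecreasing function $\delta$ with $\delta(0+)=0$.

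By (F3), $S_n$ dominates a sum of $\lfloor(n-1)/(\ell+1)\rfloor$ independent copies of $S_\ell$. Require a fraction $a$ of them to be at least $\zeta\ell$ and the others to be at least $\zeta'\ell$. This gives

$$\limsup_nI_n(a\zeta+(1-a)\zeta')\le aI_\ell(\zeta)+(1-a)I_\ell(\zeta')+\delta(1/\ell).$$

Taking $\zeta=\zeta'$ and the lower limit in $\ell$ proves convergence. The same inequality then proves convexity. The modulus $\delta$ gives continuity and uniform convergence, and (F4) identifies the zero set.

### 5.2 The value at density one

Start with one active particle at each site of $[1,n]$. Suppose no particle has been lost and the sleeping particles are exactly those at $1,\dots,j$. The particle at $j+1$ falls asleep with probability $p$. Otherwise it jumps, and we let it walk over occupied sites until it returns or is lost.

An excursion to the right leaves $j$ unchanged and loses the particle with probability $1/(n-j)$. An excursion to the left has depth $\kappa$, where $\mathbb P(\kappa\ge i)=1/i$. It replaces $j$ by $j-\kappa$, and it loses the particle if $j-\kappa<0$.

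Thus $j$ is a random walk from 0 with steps $+1$, $0$ and $-\kappa$, of probabilities $p$, $\frac{1-p}2$ and $\frac{1-p}2$. We have $S_n=n$ exactly when it reaches $n$ before any loss. For a step $X$ and $\gamma>0$, summation by parts gives

$$\mathbb Ee^{\gamma X}-1=(e^\gamma-1)\Big(p+\frac{1-p}2\log(1-e^{-\gamma})\Big).$$

This vanishes at $\gamma=-\log(1-e^{-2\lambda})$. Tilting the steps by $e^{\gamma X}$ yields a walk with positive drift. Then $\mathbb P(S_n=n)=e^{-\gamma n}q_n$, where $q_n$ is the probability that the tilted walk reaches $n$ without loss.

With probability bounded below, the tilted walk stays nonnegative and reaches $n-\lceil\sqrt n\rceil$ within $Cn$ steps. Given such a path, no loss has occurred with probability at least $(1-n^{-1/2})^{Cn}$. Requiring the next $\lceil\sqrt n\rceil$ steps to be $+1$ gives $q_n\ge e^{-C\sqrt n}$. Hence $I(1)=\gamma$.

### 5.3 The slope at the critical density

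Suppose that the right derivative of $I$ at $\zeta_c$ is $\theta>0$. We show that particle numbers would then fluctuate too little to be compatible with (3.2).

By convexity, $I(\zeta)\ge\theta(\zeta-\zeta_c)$, so $\mathbb Ee^{\theta(S_n-\zeta_cn)}\le e^{o(n)}$. Applying (F3) with $n=j(\ell+1)-1$ and letting $j\to\infty$, we obtain $\mathbb Ee^{\theta(S_\ell-\zeta_c\ell)}\le e^\theta$ for every $\ell$.

Cut $[1,n]$ into $j$ consecutive intervals of length $\ell$ and at most two shorter end pieces. Let $H_i$ be the number of particles in the $i$-th interval minus $\zeta_c\ell$. By (3.3),

$$\mathbb E_{\pi_n}\exp\Big(\theta\sum_{i\le j}H_i^+\Big)\le(\ell+1)^{j+2}(1+e^\theta)^j.\tag{5.1}$$

Let $\nu$ be a subsequential weak limit of $\pi_n$ seen from a uniformly chosen site. It is a shift-invariant law on $\{0,1\}^{\mathbb Z}$, and it has density $\zeta_c$ by (F4). Define $H(0)=0$ and $H(x)-H(x-1)=\eta(x)-\zeta_c$. Apply Jensen's inequality to (5.1), average over the $\ell$ offsets of the partition, and let $n\to\infty$. This bounds $\mathbb E_\nu H(\ell)^+$ by $C\log(\ell+1)$. Since $H(\ell)$ is centered,

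$$\mathbb E_\nu|H(x)|\le C\log(|x|+1),\qquad x\in\mathbb Z.\tag{5.2}$$

We now use the weak-type inequality for the truncated discrete Hilbert transform [HMW73, Pet83]. It states that there is an absolute constant $C$ such that, for all $b\in\ell^1(\mathbb Z)$, $L\ge1$ and $t>0$,

$$\#\Big\{x:\Big|\sum_{z=1}^L\frac{b(x+z)-b(x-z)}z\Big|>t\Big\}\le\frac{C\|b\|_1}t.$$

For $L\ge2$, set

$$\Theta_L=\frac1{\log L}\sum_{z=1}^L\frac{H(z)-H(-z)}z.$$

Apply the inequality to $b=H\mathbf 1_{[-2L,2L]}$ at level $t\log L$. Count only the sites $|x|\le L$, and take expectations. Stationarity and (5.2) give $\nu(|\Theta_L|>t)\le C/t$. So $(\Theta_L)_L$ is tight, and

$$\inf_L\mathbb E_\nu[\arctan(\Theta_L+1)-\arctan\Theta_L]>0.\tag{5.3}$$

Let $\nu_x$ be the image of $\nu(\,\cdot\,\cap\{\eta(x)=0\})$ under filling the site $x$. Inequality (3.2) passes to the limit, so $\nu_x$ has a density $\rho_x\le1/p$ with respect to $\nu$. The sequence $(\rho_x)$ is stationary.

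Every shift-invariant event agrees $\nu$-almost surely with a tail event $B$, and $\nu_0(B)=\nu(B\cap\{\eta(0)=0\})$. Hence $\rho_0$ and $1-\eta(0)$ have the same conditional expectation given the invariant $\sigma$-algebra. By (5.2), this conditional expectation is the constant $1-\zeta_c$. By the ergodic theorem, the averages of $\rho_x$ and of $1-\eta(x)$ over $1\le x\le M$ both converge to $1-\zeta_c$ in $L^1(\nu)$.

Filling a fixed site $x\ge1$ increases $\Theta_L$ by $\frac1{\log L}\sum_{z=x}^L\frac1z$, which tends to 1. Thus, as $L\to\infty$,

$$\mathbb E_\nu[\rho_x\arctan\Theta_L]=\mathbb E_\nu[(1-\eta(x))\arctan(\Theta_L+1)]+o(1).$$

Average over $1\le x\le M$, let $L\to\infty$, and then let $M\to\infty$. Since $\zeta_c<1$, the expectation in (5.3) tends to zero, a contradiction. This completes the proof of Proposition 4.1. $\square$

## 6 Waiting for a stable odometer

In this section we prove Proposition 4.2. Throughout, $V=\mathbb Z_N\setminus\{0\}$ and $T=N^4$.

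### 6.1 A hitting time

Let $\sigma$ be the initial configuration. Let $\sigma_j$ be its restriction to $V$ plus the particles sent by the first $j$ jumps of site 0. Let $u_j$ and $\eta_j$ be the odometer and the final configuration obtained by stabilizing $\sigma_j$ in the interval $V$.

An odometer $(u,j)$ on the ring, with value $j$ at 0, is stable exactly when $u$ is stable for $\sigma_j$ in $V$ and leaves at least $k-s_0(j)$ particles there. So the least stable odometer on the ring is $(u_\tau,\tau)$, where

$$\tau=\min\{j\ge0:X_j\in\mathcal E\},\qquad X_j=(\eta_j,s_0(j)),\qquad\mathcal E=\{(\eta,s):|\eta|+s\ge k\}.$$

By the Abelian property, $(X_j)$ is a Markov chain. By (F1), $\bar\pi=\pi_{N-1}\otimes\mathrm{Bernoulli}(p)$ is stationary for it. Put $\beta=\bar\pi(\mathcal E)$. Then

$$p\,\mathbb P(S_{N-1}\ge k-1)\le\beta\le\mathbb P(S_{N-1}\ge k-1),$$

so $\beta=e^{-NI(\zeta)+o(N)}$, where $I(\zeta)>0$. By (F2), $\mathbb P(X_j\in\mathcal E)\le\beta$ for each $j$. Hence

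$$\mathbb P(\tau<t)\le t\beta,\qquad t\in\mathbb N.\tag{6.1}$$

Since $\mathcal J\ge\tau$, this already gives the bound of [LRT24, Ter24] whenever $\delta+\delta'<I(\zeta)$.

From any state, the law of the chain after $t\ge T$ steps is within $\varepsilon_N=Ne^{-N^2}$ of $\bar\pi$ in total variation. To see this, we follow [LL21]. First let each added particle walk until it finds an empty site or leaves $V$. These topplings are legal and read no marks. Extend each walk independently until it leaves $V$.

An extended walk crosses $V$ with probability $1/N$. If it does, then either the particle fills an empty site, or $V$ is full and every site is toppled. At least $N$ crossings occur, except on an event of probability at most $\varepsilon_N$. In that case $V$ is full and all current marks are unread, so completing the stabilization produces the law $\pi_{N-1}$.

### 6.2 The exponential law

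Put $\alpha=\mathbb P_{\bar\pi}(\tau=T)$. By stationarity, $\mathbb P_{\bar\pi}(\tau=t)$ is nonincreasing in $t$. Therefore

$$(T+1)\alpha\ge\mathbb P_{\bar\pi}(\tau\ge T,\ X_{2T}\in\mathcal E)\ge\beta-T\beta(\beta+\varepsilon_N).$$

So $\beta/(2T)\le\alpha\le\beta$ for large $N$, and $\varepsilon_N=o(\alpha)$.

Take any initial law and $t\ge2T$. Let $G_t$ be the event that $\tau>t-2T$ and that the first visit to $\mathcal E$ from time $t-T$ onwards occurs at time $t$. Then $\{\tau=t\}\subset G_t$ and

$$\mathbb P(G_t)=\mathbb P(\tau>t-2T)\,(\alpha+O(\varepsilon_N)).$$

In particular, $\mathbb P(\tau=t)\le2\alpha$. On $G_t\setminus\{\tau=t\}$ we have $t-2T<\tau<t-T$ and $X_t\in\mathcal E$. For $t\ge4T$, this has probability at most $2T\alpha(\beta+\varepsilon_N)$. It follows that $\mathbb P(\tau=t)=\alpha\,\mathbb P(\tau\ge t)+o(\alpha)$. Solving this recursion gives

$$\mathbb P(\tau\ge t)=(1-\alpha)^{t-4T}\,\mathbb P(\tau\ge4T)+o(1),$$

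uniformly in $t\ge4T$ and in the initial law.

By (6.1), $\alpha\tau$ converges in law to an exponential variable of mean one. The last display also gives $\mathbb P(\tau>1/\alpha)\le1/2$ from every state, for large $N$. By the Markov property, $\alpha\tau$ is uniformly integrable, so $\alpha\mathbb E\tau\to1$.

To pass from $\tau$ to $\mathcal J$, label the sites $0,\dots,N-1$ and sum $x(N-x)$ over the positions of the particles. Add the number of jumps so far, and subtract $N$ times the number of jumps from 0. Indexed by jumps, this is a martingale with increments at most $2N$. Since $\mathbb E\mathcal J<\infty$, optional stopping gives

$$|\mathbb E\mathcal J-N\mathbb E\tau|\le N^3,\qquad\mathbb E(\mathcal J-N\tau)^2\le2N^6+8N^2\,\mathbb E\mathcal J.$$

As $\alpha$ is exponentially small, $\mathbb E\mathcal J\sim N/\alpha$, and $\mathcal J/\mathbb E\mathcal J$ has the same limit law as $\alpha\tau$.

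### 6.3 Computing $\alpha$

Let $\mathcal C$ be the set of words in $\mathcal C_N$ with $k$ particles. Let $\mathcal C'$ be the set of ring words with $k$ particles and no bubble satisfying $v(0)\le T$. We first show that

$$\alpha=g_{N-1}\,m(\mathcal C').\tag{6.2}$$

Take $\sigma=r\ge1$ on $V$ and $\sigma(0)=k-r(N-1)$, which may be negative. The chain is then stationary, and the description of stable odometers in Section 6.1 remains valid.

If $\tau=T$, then $|\eta_T|\le|\eta_{T-1}|+1\le k$, so $\eta(0):=k-|\eta_T|$ lies in $\{0,1\}$. By (3.1), $\tau=T$ exactly when $u=(u_T,T)$ belongs to $\mathcal U_\sigma$ and $\omega(u)$ has no bubble $v\le u$.

Condition on the stack at 0 and apply Lemma 3.1(ii) in $V$. The requirement $s_0(T)\ge\eta(0)$ contributes the weight $p^{\eta(0)}$. Thus, for every measurable set $F$ of ring words,

$$\lim_{r\to\infty}\mathbb P(u\in\mathcal U_\sigma,\ \omega(u)\in F)=g_{N-1}\,m(F\cap\{|\eta|=k,\text{ allowed on }V\}).\tag{6.3}$$

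Since $u_T\ge r-1$, the truncation used for Lemma 3.1(ii) turns (6.3) into (6.2).

A word in $\mathcal C'\setminus\mathcal C$ has a bubble with $|v|>T$ on a proper arc. By Lemma 2.2, $g_{N-1}m(\mathcal C'\setminus\mathcal C)\le Ce^{-cN^2}=o(\alpha)$.

A word in $\mathcal C\setminus\mathcal C'$ has an everywhere positive bubble with $v(0)\le T$. Suppose that $\omega(u)$ has such a bubble bounded by $D<r$, and put $j=T-v(0)$. Since $u$ and $u-v$ are stable, we have $|\eta_T|\ge k-1$, $|\eta_j|\ge k-1$ and $u_T\ge u_j+1$. Apply Lemma 2.1 for each $j<T$, use (6.3), and let $D\to\infty$. We get

$$g_{N-1}\,m(\mathcal C\setminus\mathcal C')\le T\,\mathbb P(S_{N-1}\ge k-1)^2=o(\alpha).$$

Therefore $\alpha\sim g_{N-1}m(\mathcal C)=W_N(h)/(2N)$, which proves Proposition 4.2. $\square$

## 7 Junction estimates

We now give each vacancy a weight $y$. Fix $y_0\in(0,1)$. From here on, constants may depend on $y_0$ but are uniform in $y\in[0,y_0]$. With the convention $0\log0=0$, define

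$$\psi(y)=\max_{\zeta\in[0,1]}\{(1-\zeta)\log y-I(\zeta)\}.$$

Let $m_y=2e^{-\psi(y)}y^{1-\eta}\,m$ on letters, and use the same symbol for its products. Put

$$a_n=m_y(\mathcal A_n)=(n+1)e^{-n\psi(y)}\,\mathbb Ey^{n-S_n},\qquad a_n^*=\max_{0\le j\le n}a_j,$$

where $a_0=1$. Proposition 4.1 gives $a_n^{1/n}\to1$. By (B1) the sequence is submultiplicative, so $a_n\ge1$.

**Lemma 7.1.** *For all $n$ and $x$, $m_y(\mathcal B_{n,x})\le Ce^{-cn}$.*

*Proof.* Define $\psi_2$ like $\psi$, with $2I$ in place of $I$. Both functions are continuous on $[0,y_0]$. By Lemma 3.2 and Proposition 4.1,

$$m_y(\mathcal B_{n,x})\le e^{n(\psi_2(y)-\psi(y))+o(n)}+Ce^{-cn^2},$$

uniformly in $y$ and $x$. If $\psi_2(y)=\psi(y)$, the maximum defining $\psi(y)$ is attained at a zero of $I$, that is, at some $\zeta\le\zeta_c$. For $y>0$ this is impossible, because $I'(\zeta)=0$ there and $\log y<0$. For $y=0$ the only maximizer is $\zeta=1$. Hence $\psi-\psi_2\ge c$ on $[0,y_0]$. $\square$

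A *junction* is a word on $[-i,j]$ that is allowed on $[-i,-1]$ and on $[1,j]$. Given positive integers $\ell$ and $D$, call it *tame* if, after setting $\eta(0)=0$, all its bubbles are supported in $[-\ell,\ell]$ and bounded by $D$. Otherwise call it *wild*.

A *ring junction* is a word on $\mathbb Z_N$, with $N>2\ell+2$, that is allowed on $\mathbb Z_N\setminus\{0\}$. Its tameness is defined in the same way, using only the bubbles that vanish somewhere.

To *seal* a word at 0, set $\eta(x)=1$ for $0<|x|\le\ell$, and set to 0 all marks of index at most $D$ at the sites $|x|\le\ell$. This fixes finitely many binary variables. So if sealing maps $F$ into $F'$, then

$$m_y(F)\le K\,m_y(F'),\qquad K=(1+1/p)^{2\ell}(1-p)^{-(2\ell+1)D}.\tag{7.1}$$

**Lemma 7.2.** *(i) Sealing makes a tame junction allowed, and it sends a tame ring junction into $\mathcal C_N$.*

*(ii) For every $\epsilon>0$ there are $\ell$ and $D$ such that the wild junctions on $[-i,j]$ have $m_y$-measure at most $\epsilon a_i^*a_j^*$, and the wild ring junctions have measure at most $\epsilon a_N^*$.*

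*Proof.* (i) Let $v$ be a bubble of the sealed word; on the ring, assume that it vanishes somewhere. By (B2), $v$ is supported in $[-\ell,\ell]$ and bounded by $D$. Thus $\eta+\Phi v\le0$ on its support. The sum of $\Phi v$ over the support counts the jumps leaving it, so it is nonnegative. Hence $\eta=0$ on the support, which must be $\{0\}$. But then $\Phi v(0)=v(0)>0$, a contradiction.

(ii) By (B1), each relevant bubble is supported on an interval containing 0. If that interval has length $n$, the subword on it lies in a set $\mathcal B_{n,x}$. The subwords outside it are allowed, and they contribute a factor of at most $a_i^*a_j^*$, or $a_N^*$ on the ring.

Apart from this factor, the words with a bubble not supported in $[-\ell,\ell]$ contribute at most $\sum_{n>\ell}Cne^{-cn}$, by Lemma 7.1. Those with a bubble supported in $[-\ell,\ell]$ and exceeding $D$ contribute at most $C^\ell e^{-cD/\ell^2}$, by Lemma 2.2. Choose $\ell$ large, and then $D$ large. $\square$

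Define

$$Z_N(h)=e^{-N\psi(y)}y^hW_N(h),\qquad Z_N=\sum_hZ_N(h)=m_y(\mathcal C_N).$$

**Lemma 7.3.** *There is $A<\infty$ such that $a_n\le A$ for all $n$. For large $N$,*

$$c\le Z_N\le A^2,\qquad m_y(\mathcal C_N\cap\{\eta(0)=0\})\ge cy.$$

*Proof.* Use Lemma 7.2 with $\epsilon=1/2$, and choose $j\le n$ with $a_j=a_n^*$. The junctions on $[-j,j]$ have measure at least $a_1a_j^2\ge a_j^2$, so the tame ones have measure at least $a_j^2/2$. Sealing them gives

$$\frac{a_{2n+1}^*}{2K}\ge\Big(\frac{a_n^*}{2K}\Big)^2.$$

If $a_n^*>2K$ for some $n$, iteration gives exponential growth along a subsequence, contrary to $a_n^{1/n}\to1$. So we may take $A=2K$. Also $Z_N\le a_1a_{N-1}\le A^2$.

Now use Lemma 7.2 with $\epsilon=1/(2A)$. The ring junctions have measure at least $a_1a_{N-1}\ge1$, so the tame ones have measure at least $1/2$. Being a tame ring junction does not depend on $\eta(0)$, so those with $\eta(0)=0$ carry the fraction $y/(y+p)$ of this measure. Sealing leaves $\eta(0)$ unchanged, and (7.1) gives both lower bounds. $\square$

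## 8 Joining two rings

**Proposition 8.1.** *For large $N$ and $M\in\{N,N+1\}$,*

$$\sum_h\Big|Z_{N+M}(h)-\sum_{j}Z_N(j)Z_M(h-j)\Big|\le Ce^{-cN^{1/3}}.$$

*Proof.* Consider arrays made of two rows of letters, of lengths $N$ and $M$, with the product measure $m_y$. The *parallel closure* joins the end of each row to its own beginning and produces two rings. The *crossed closure* joins the end of each row to the beginning of the other and produces one ring of length $N+M$. For either closure, let $\mathcal G$ be the set of arrays that are allowed on every proper arc. We must compare the two sets $\mathcal G$, keeping track of the number of vacancies.

Let $R=\lfloor N^{2/3}\rfloor$ and $Q=\lfloor N/(2R)\rfloor$. Split the first $2RQ$ columns into $Q$ *windows* of width $2R$. A window contains two left half-words and two right half-words, each of length $R$. Call it *swappable* if all four concatenations of a left half with a right half are allowed. For either closure, let $\mathcal G^*$ be the set of arrays that have a swappable window and are allowed on every arc of at most $R$ sites.

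*Step 1: a bijection.* Cut the rows in the middle of the first swappable window, writing them as $\omega_1'\omega_1''$ and $\omega_2'\omega_2''$. Replace them by $\omega_2'\omega_1''$ and $\omega_1'\omega_2''$. This preserves the set of swappable windows, so it is an involution. It also preserves $m_y$ and the number of vacancies.

The crossed closure of the new array is the cyclic word $\omega_2'\omega_1''\omega_1'\omega_2''$. It differs from the parallel closure of the old array only in the two links at the cut. An arc of at most $R$ sites that uses one of these links lies in one of the four allowed concatenations. So the involution exchanges the two sets $\mathcal G^*$. It remains to bound $m_y(\mathcal G\,\triangle\,\mathcal G^*)$ for each closure.

*Step 2: long forbidden arcs.* An array in $\mathcal G^*\setminus\mathcal G$ has a shortest proper arc that is not allowed, of some length $n>R$. By (B1) and (B2), the subword on this arc lies in $\mathcal B_{n,x}$, with $x$ its first site. The other sites can be split into at most $CN/R$ arcs of at most $R$ sites, and each of these is allowed. By Lemmas 7.1 and 7.3,

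$$m_y(\mathcal G^*\setminus\mathcal G)\le CN\,A^{CN/R}\sum_{n>R}e^{-cn}\le Ce^{-cR}.$$

*Step 3: finding a swappable window.* Cutting each row in two shows that $m_y(\mathcal G)\le A^4$. For an array in $\mathcal G$, each concatenation of a left and a right half-word is a junction, with origin at the last letter of the left half. The two concatenations within a row are allowed. Call the window *good* if the other two are tame.

Choose $\epsilon$ with $2A^4\sqrt{2\epsilon}\le e^{-1}$, and let $\ell$, $D$ and $K$ be the corresponding constants from Lemma 7.2 and (7.1). The quadruples of allowed half-words have measure at most $A^4$. Those that do not form a good window have measure at most $2\epsilon A^4$. The two leftover pieces of the rows contribute at most $A^2$. Hence the arrays in $\mathcal G$ with fewer than $Q/2$ good windows have measure at most

$$A^2\,2^QA^{4Q}(2\epsilon)^{Q/2}\le A^2e^{-Q}.\tag{8.1}$$

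Sealing both rows at the origin of a good window makes that window swappable, by Lemma 7.2(i) and (B2). It keeps the array in $\mathcal G$ and, as $R>\ell$, changes no other window. Arrays in $\mathcal G\setminus\mathcal G^*$ have no swappable window. So for each set $\mathcal H$ of windows,

$$K^{-2\#\mathcal H}\,m_y(\mathcal G\setminus\mathcal G^*;\ \text{all windows of }\mathcal H\text{ are good})\le m_y(\mathcal G;\ \text{the set of swappable windows is }\mathcal H).$$

The events on the right are disjoint. Summing over $\mathcal H$ gives

$$\int_{\mathcal G\setminus\mathcal G^*}(1+K^{-2})^{\#\{\text{good windows}\}}\,dm_y\le A^4.$$

Together with (8.1), this yields $m_y(\mathcal G\setminus\mathcal G^*)\le Ce^{-cQ}$. $\square$

**Corollary 8.2.** *We have $\log Z_N=O(e^{-cN^{1/3}})$.*

*Proof.* By Proposition 8.1 and Lemma 7.3, $2\log Z_N-\log Z_{2N}=O(e^{-cN^{1/3}})$. Since $\log Z_N$ is bounded,

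$$\log Z_N=\sum_{i\ge0}2^{-i-1}\big(2\log Z_{2^iN}-\log Z_{2^{i+1}N}\big)=O(e^{-cN^{1/3}}).\qquad\square$$

## 9 Fixing the number of particles

In this section we prove Proposition 4.3. Let $Y_N$ be a random variable with $\mathbb P(Y_N=j)=Z_N(j)/Z_N$.

### 9.1 Smoothness and strict convexity

Put $P_N(y)=\sum_jW_N(j)y^j$ and $f_N=\frac1N\log P_N$. By Corollary 8.2, $f_N=\psi+O(e^{-cN^{1/3}})$ on $[0,y_0]$. Filling a vacancy preserves $\mathcal C_N$, so

$$p\,j\,W_N(j)\le N\,W_N(j-1).\tag{9.1}$$

Thus $0\le P_N^{(i)}\le(N/p)^iP_N$, and so $|f_N^{(i)}|\le C_iN^i$ for $i\ge1$.

In the supremum norm on $[0,y_0]$, the Landau–Kolmogorov inequality reads

$$\|g^{(i)}\|\le C_i\big(\|g\|+\|g\|^{1/2}\|g^{(2i)}\|^{1/2}\big).$$

Apply it to $g=f_{2N}-f_N$, and sum along $N,2N,4N,\dots$. This shows that $\psi\in C^\infty[0,y_0]$ and that $\|f_N^{(i)}-\psi^{(i)}\|\le C_ie^{-cN^{1/3}}$. With $\mu(y)=y\psi'(y)$ and $\chi(y)=y\mu'(y)$, we obtain

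$$\mathbb EY_N=N\mu(y)+O(ye^{-cN^{1/3}}),\qquad\operatorname{Var}Y_N=N\chi(y)+O(ye^{-cN^{1/3}}).\tag{9.2}$$

By Lemma 7.3 and rotation invariance, $\mathbb P(Y_N\ge1)\ge cy$ and $\mathbb EY_N\ge cNy$. So some $j\ge1$ has probability at least $cy/N$. By (9.1), both $j$ and $j-1$ then have probability at least $cy/N^2$. Consequently,

$$\operatorname{Var}Y_N\ge\frac{cy}{N^2},\qquad|\mathbb Ee^{\mathrm itY_N}|\le\exp\Big(-\frac{cyt^2}{N^2}\Big)\quad\text{for }|t|\le\pi.\tag{9.3}$$

Comparing the lower bounds on the mean and the variance with (9.2), for one large fixed $N$, gives

$$cy\le\mu(y)\le Cy,\qquad cy\le\chi(y)\le Cy.\tag{9.4}$$

Since $y_0$ was arbitrary, $\mu$ is smooth with positive derivative on $(0,1)$.

Let $\zeta\in(\zeta_c,1)$, and let $\theta$ be any subgradient of $I$ at $\zeta$. Then $0<\theta<\infty$, and $\zeta$ attains the maximum that defines $\psi(y)$ for $y=e^{-\theta}$. Differentiating in $y$ gives $\mu(y)=1-\zeta$. So $\theta$ is unique and depends smoothly on $\zeta$, and

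$$I(\zeta)=(1-\zeta)\log y-\psi(y),\qquad I'(\zeta)=-\log y,\qquad I''(\zeta)=\frac1{\chi(y)}>0.\tag{9.5}$$

This proves the first assertion of Proposition 4.3.

### 9.2 The local limit theorem

Let $k/N\to\zeta\in(\zeta_c,1]$ and $h=N-k$. If $h=0$, Corollary 8.2 at $y=0$ gives $W_N(0)\sim e^{-NI(1)}$, as required.

For $h\ge1$, choose $y=e^{-I'(k/N)}$. Then $N\mu(y)=h$, and $y$ stays below some $y_0<1$. By (9.4), both $Ny$ and $N\chi(y)$ are of order $h$. By (9.5),

$$W_N(h)=e^{-NI(k/N)}\,Z_N\,\mathbb P(Y_N=h).$$

As $Z_N\to1$, it remains to prove that $\mathbb P(Y_N=h)\sim1/\Gamma$.

Halve $N$ repeatedly, with rounding, until all parts equal $L$ or $L+1$, where $(\log N)^4\le L\le3(\log N)^4$. Let $\Sigma$ be the corresponding sum of independent copies of $Y_L$ and $Y_{L+1}$. By Proposition 8.1 and Lemma 7.3, the total variation distance between $Y_N$ and $\Sigma$ is at most $CNe^{-cL^{1/3}}=o(1/N)$. By (9.2),

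$$\mathbb E\Sigma=h+o(1/N),\qquad\operatorname{Var}\Sigma=N\chi(y)+o(1/N).$$

Passing to subsequences, we distinguish two cases.

- **$h\ge L^6$.** The summands are bounded by $L+1=o(\sqrt h)$, so $\Sigma$ satisfies the central limit theorem. If $|t|\le1/(L+1)$, a summand $Y$ with an independent copy $Y'$ satisfies
$$|\mathbb Ee^{\mathrm itY}|^2=\mathbb E\cos(t(Y-Y'))\le1-\tfrac23t^2\operatorname{Var}Y.$$
So $|\mathbb Ee^{\mathrm it\Sigma}|\le e^{-cht^2}$ in this range. For $1/(L+1)\le|t|\le\pi$, (9.3) gives $|\mathbb Ee^{\mathrm it\Sigma}|\le e^{-ch/L^5}\le e^{-ch^{1/6}}$. Fourier inversion and dominated convergence yield
$$\mathbb P(\Sigma=h)\sim(2\pi N\chi(y))^{-1/2}.$$
If $\zeta<1$, this is asymptotic to $1/\Gamma$ by (9.5). If $\zeta=1$, then $y\to0$ and $\chi/\mu=1+y\psi''/\psi'\to1$. So $N\chi(y)\sim h$, and Stirling's formula gives the same conclusion.

- **$1\le h<L^6$.** Here $\zeta=1$. By (9.1), each summand satisfies $\mathbb EY\le CLy$ and $\mathbb EY(Y-1)\le C(Ly)^2$. It is therefore within $C(Ly)^2$, in total variation, of the Poisson law with the same mean. These errors add up to at most $CLh^2/N=o(h^{-1/2})$. Hence $\mathbb P(\Sigma=h)\sim e^{-h}h^h/h!=1/\Gamma$.

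In both cases $1/\Gamma\ge cN^{-1/2}$, so the same asymptotics hold for $\mathbb P(Y_N=h)$. This proves Proposition 4.3. $\square$
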